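\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\poly}{\mathrm{poly}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\title{Minimum Cut in Deterministic Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The minimum cut problem is to divide an undirected graph with $n$ vertices and $m$ weighted edges into two nonempty sides joined by as little weight as possible. Gawrychowski, Mozes and Weimann solved it with high probability in $O(m\log^2 n)$ time and in $O(m\log n+n^{1+\epsilon})$ time. A very recent algorithm of Gholami and Hajiaghayi takes linear time to succeed with constant probability, and $O(m\log n)$ time to succeed with high probability. The best deterministic bound is $m\log^{O(1)}n$. We give a deterministic $O(m+n)$ time algorithm on the word RAM. In place of a collection of spanning trees, it computes a constant number of circular orders of the vertices such that every minimum cut is an interval in one of them.
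\end{abstract}

\section{Introduction}

Karger~\cite{Karger} gave the first near-linear time algorithm for the minimum cut of a weighted undirected graph. It samples $O(\log n)$ spanning trees, one of which w.h.p.\ has at most two edges in the minimum cut, and searches each tree in $O(m\log^2 n)$ time. Faster searches were found by Gawrychowski, Mozes and Weimann~\cite{GMW}, who reached $O(m\log^2 n)$ total time, and by Mukhopadhyay and Nanongkai~\cite{MN}. The note~\cite{Note} simplified the latter approach. It obtained the bounds $O(m\log^2 n+n\log^3 n)$ and $O(m\log n+n^{1+\epsilon})$ for weighted graphs, and $O(m\log^{3/2}n+n\log^3 n)$ for unweighted graphs.

In November 2026, Gholami and Hajiaghayi~\cite{GH} announced a Monte Carlo algorithm that runs in linear time and succeeds with constant probability.\footnote{Another version of their preprint, under a different title, states the weaker bound $(m+n)2^{O(\log^* n)}$.} Repeating it gives $O(m\log n)$ time w.h.p. Deterministic algorithms have been slower. Following Kawarabayashi and Thorup~\cite{KT} and Li~\cite{Li}, Henzinger, Li, Rao and Wang~\cite{HLRW} obtained $m\log^{O(1)}n$ time for weighted graphs. Korhonen~\cite{Korhonen} obtained linear time for unweighted graphs whose minimum cut is bounded by a constant.

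\paragraph{Our results.}
We remove both the last logarithmic factor and the randomness.

\begin{theorem}\label{thm:main}
A minimum cut of an undirected graph with nonnegative integer weights can be found deterministically in $O(m+n)$ time on a word RAM in which a weight fits in a word.
\end{theorem}

The bound is optimal for all densities, but the hidden constant is enormous. The algorithm also rounds weights, so unlike that of~\cite{GH} it does not work in the model where weights can only be added, subtracted and compared.

The plan is as follows. Given a circular order of the vertices, its lightest interval can be found in linear time. One order cannot have all near-minimum cuts as intervals: in a wheel with a heavy rim and light spokes, there is no place for the hub. We therefore maintain nine orders, such that every near-minimum cut is an interval in at least seven. To find them we contract the graph so that every near-minimum cut survives after a few vertices change sides, and recurse. We then try all local ways of undoing these changes. This gives many orders, which we merge back into nine.

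The contraction step follows the scheme of~\cite{KT,Li,HLRW}. The new ingredients are a linear time construction of the clusters, the merging and lifting of orders, and a deterministic way of reducing the number of light edges.

\paragraph{Roadmap.}
Section~\ref{sec:tools} collects the tools that we take from earlier work. Section~\ref{sec:orders} shows how to search and merge orders, and Section~\ref{sec:strong} constructs the clusters. Section~\ref{sec:nine} combines the two for graphs with few light edges, and Section~\ref{sec:light} reduces the general case to that one.

\section{Tools from Earlier Work}\label{sec:tools}

We assume that the input is connected by edges of positive weight. A \emph{cut} is a vertex set $S$, identified with its complement when convenient, and $f(S)$ is its weight. The cuts $\emptyset$ and $V$ are \emph{trivial}. A cut \emph{splits} a set that has vertices on both of its sides. Two cuts $S,T$ \emph{cross} if $S\cap T$, $S\setminus T$, $T\setminus S$ and $V\setminus(S\cup T)$ are all nonempty. Degrees are weighted. The parts of a vertex partition are \emph{clusters}, and its \emph{cost} is the total weight of the edges between different clusters.

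An \emph{order} is a circular order of the vertices, and a \emph{gap} is the place between two consecutive vertices. The set $\partial S$ of \emph{gaps of $S$} consists of the gaps whose two vertices are separated by $S$. Thus $\partial(S\sd T)=\partial S\sd\partial T$. We call $S$ an \emph{interval} if $|\partial S|\le 2$. A cut that contains $k$ edges of a tree has at most $2k$ gaps in the preorder of that tree, and in its restriction to any subset.

\subsection{Contractions, local searches and expanders}

The first lemma is the contraction of Nagamochi and Ibaraki~\cite{NI}, with capped keys as in~\cite{HNS}.

\begin{lemma}\label{lem:NI}
Given a graph and $t>0$, we can find a partition of cost at most $2tn$ such that no cut of weight less than $t$ splits a cluster. The time is linear in the number of edges.
\end{lemma}
\begin{proof}
Ignore isolated vertices. Round the weights down to multiples of $t/\lceil m/n\rceil$, losing at most $tn$ in total. The key of an unscanned vertex is its weight to the scanned vertices, capped at $t$. Repeatedly scan a vertex of largest key. With one bucket per key value this takes $O(m)$ time. Mark an edge if, once it is scanned, the key of its unscanned endpoint is $t$. The unmarked edges weigh less than $tn$, and the clusters are the components of the marked edges.

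Fix a cut. Take the largest key on each side, and let $\Phi$ be the smaller of the two. When $v$ is about to be scanned, $\Phi$ is the largest key on the side opposite to $v$. So $\Phi$ never exceeds the weight of the cut edges scanned so far. If a cut edge is marked, then this weight has reached $t$.
\end{proof}

For constant $c$, all cuts of weight at most $c$ times the minimum can be listed deterministically in polynomial time~\cite{NNI}. We also need local versions of such searches. Part (a) below is the local flow of Orecchia and Zhu~\cite{OZ}. Part (b) is Karger's counting argument~\cite{Karger} applied locally; see~\cite{EHL} for a related procedure.

\begin{lemma}\label{lem:local}
Suppose that every vertex $v$ has at most $\Delta$ neighbors and a penalty $h(v)\ge\gamma>0$. Let $F(B)=f(B)+\sum_{v\in B}h(v)$.
\begin{enumerate}
\item[(a)] Given $k$ and disjoint sets $I,O$, in $\Delta\cdot\poly(|I|+|O|+k/\gamma)$ time we can minimize $F(B)$ over the sets $B\supseteq I$ that avoid $O$, or report that the minimum exceeds $k$.
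\item[(b)] If $F(B)\ge 1/4$ for all nonempty $B$, then the connected sets that contain a given vertex and have $F(B)\le 3$ can be listed in $\poly(\Delta/\gamma)$ time.
\end{enumerate}
\end{lemma}
\begin{proof}
Join every $v$ to a new sink by an edge of weight $h(v)$. For (a), merge $O$ into the sink and run Dinic's algorithm from $I$, stopping if the flow exceeds $k$. At most $k/\gamma$ sink edges become saturated. A shortest augmenting path enters the sink no later than at its first vertex with an unsaturated sink edge. So we only explore from $I$ and from saturated vertices, and both the number of phases and the path lengths are $O(1+k/\gamma)$.

For (b), we first count the sets. The graph with the sink has a fractional packing of spanning trees of value $1/8$~\cite{NW}. Each of our sets therefore cuts at most $48$ edges in at least half of the trees, counted by weight. It suffices to count the sets that do so in one fixed tree. Such a set has at most $3/\gamma$ vertices and consists of at most $48$ subtrees. List these so that each has a vertex adjacent to an earlier one. A subtree is determined by that vertex and by the at most $48$ steps at which a depth-first search from it meets a cut edge. This leaves $\poly(\Delta/\gamma)$ possibilities.

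To list the sets, grow $I$ from the given vertex. Branch on whether an undecided neighbor of $I$ joins $I$ or $O$, and use (a) to discard branches with minimum above $3$. Since $F$ is additive over components, every remaining branch leads to a listed set. The depth is $O(\Delta/\gamma)$.
\end{proof}

An \emph{expander} on a given set is an unweighted graph of maximum degree at most $9$ in which every subset $A$ of at most half the vertices has $\Omega(|A|)$ outgoing edges. One can be built deterministically in linear time~\cite[Theorem 2.4]{CGLNPS}. If a partition of an expander has cost $x$, then all but $O(x)$ vertices lie in its largest cluster.

\subsection{Polygons and PQ-trees}\label{sec:polygon}

Suppose the minimum cut is at least $1$. Take a family of at least two cuts, each of weight at most $1.05$, whose crossing graph is connected. Its \emph{atoms} are the maximal vertex sets that no member splits. The polygon representation of Bencz\'ur and Goemans~\cite{BG} (see also~\cite[Section 4]{KKO}) classifies the atoms as \emph{outside} or \emph{inside}, with two properties.
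\begin{itemize}
\item The outside atoms can be placed on a circle so that those on either side of any member form a nonempty arc. Two members cross if and only if they cross on the outside atoms.
\item For every inside atom there are sides $C_1,\ldots,C_k$ of members, $k\ge4$, that all avoid it, such that cyclically consecutive sides cross and all other pairs are disjoint.
\end{itemize}

Call a family of cuts \emph{circular} if some order makes all of them intervals. A connected family without inside atoms is thus circular. Any family is circular if each component of its crossing graph is~\cite{FG}.

Finally, suppose a circular family is given as $O(n)$ intervals in each of $k$ orders. Then a common order can be found in $O(kn)$ time, by building a PQ-tree for each of the $k$ subfamilies~\cite{MM} and intersecting these trees~\cite{Booth}.

\section{Searching and Merging Orders}\label{sec:orders}

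In this section we fix a root vertex and represent each cut by its side that avoids the root. An order becomes a sequence $v_1,\ldots,v_{n-1}$, and its nontrivial intervals are the sets $[l,r]=\{v_l,\ldots,v_r\}$.

\subsection{Searching one order}

Finding the lightest interval is the single-path case of the problem studied in~\cite{MN,Note,GH}. We also need a short description of all the light intervals.

\begin{lemma}\label{lem:sweep}
The lightest nontrivial interval of an order can be found in $O(m)$ time. Given $\theta\le2$ and $0<\epsilon\le 1$, in $O(m+n/\epsilon)$ time we can find at most $2n$ intervals of weight at most $\theta+\epsilon$, called \emph{generators}, such that every nontrivial interval of weight at most $\theta$ is the intersection of two generators.
\end{lemma}
\begin{proof}
We sweep $r$ from left to right, and give each $l\le r$ the value $f([l,r])$. Advancing to $r$ adds the degree of $v_r$ to all values. Then, for every edge $v_yv_r$ of weight $w$ with $y<r$, it subtracts $2w$ from the values of all $l\le y$. Finally it appends $l=r$.

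Call $l$ a \emph{record} if its value is smaller than all values to its left. We only subtract from prefixes, so a position that is not a record never becomes one. We keep the list of records, the differences between consecutive records, and the value of the last record, which is the minimum. An edge affects only the difference following the last record $l\le y$, and possibly the minimum. While that difference is not positive we delete the next record. Locating $l$ is an interval union-find query, which takes $O(1)$ amortized time~\cite{GT}. This proves the first claim.

For the second claim, divide the list into groups of consecutive records. The values in one group must span at most $\epsilon$, and those in two adjacent groups must span more than $\epsilon$. A new record starts its own group. Differences only shrink, so the invariant is maintained by merging groups, using a second interval union-find structure. After step $r$, walk through the groups from the right to the leftmost group that contains a value of at most $\theta$, if there is one. This visits $O(1/\epsilon)$ groups. Output $[l',r]$, where $l'$ is the first record of that group.

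The output has weight at most $\theta+\epsilon$. It contains every $[l,r]$ of weight at most $\theta$, because the leftmost such $l$ is a record. A symmetric sweep gives a generator $[l,r']\supseteq[l,r]$, and the intersection of the two is $[l,r]$.
\end{proof}

\subsection{Merging many orders}

The generators of different orders need not form a circular family. The next lemma shows that a breadth-first search removes the obstruction.

\begin{lemma}\label{lem:layers}
Suppose the minimum cut is at least $1$, and take a family of cuts of weight at most $1.05$ with a connected crossing graph. The cuts in any eight consecutive layers of a breadth-first search of the crossing graph form a circular family.
\end{lemma}
\begin{proof}
If layers $t,\ldots,t+7$ are not circular, then one of their components has an inside atom. Take a vertex $h$ in that atom and sides $C_1,\ldots,C_k$ as in Section~\ref{sec:polygon}. For this proof, represent every cut by its side that avoids $h$. On the circle of the whole family, draw this side as an open arc whose ends lie midway between atoms. Two sides that do not cross are nested or disjoint. The intersection graph of the arcs of $C_1,\ldots,C_k$ is a chordless cycle of length at least four, so these arcs cover the circle.

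We claim that some arc is connected to the arc of every $C_i$ by at most nine steps between intersecting arcs. If $t\le1$, the source of the search is such an arc. Otherwise let $\cE$ consist of layers $0,\ldots,t-2$. It is connected, and none of its members crosses any $C_i$. A member of $\cE$ that contains one $C_i$ would contain the next one too, and hence the whole circle, which is impossible. Say the source meets $C_1$. Then it lies inside $C_1$, and by connectivity so does all of $\cE$. So every arc of layer $t-1$ meets the arc of $C_1$, and every $C_i$ is within eight steps of that layer. This proves the claim.

Starting from this arc and extending nine times as far as possible in both directions, we cover the circle with at most $19$ arcs. Take a minimal subcover, with $s\le19$ arcs. If $s=2$, the two sides cross but their arcs do not. So $s\ge3$.

Number the arcs cyclically. Let $Z_i$ be the set of vertices that lie in sides $i$ and $i+1$ and in no other, and let $Z_0\ni h$ be the set of vertices that lie in none. These $s+1$ sets are nonempty. An edge leaving one of them is cut by at least one side, and an edge joining two of them is cut by at least two. Hence $1.05s\ge\sum_i f(Z_i)\ge s+1$, contradicting $s\le19$.
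\end{proof}

To run the search quickly we need a condition on the orders. A list of orders is \emph{$z$-complete up to $\theta$} if the following holds whenever $S$ and $T$ are nontrivial sets of weight at most $\theta$ and $S$ splits $T$. In some order of the list, both have at most $z$ gaps, and $S$ separates two vertices of $T$ that are at most $z$ positions apart. Adding orders to a list preserves this property.

\begin{lemma}\label{lem:merge}
Suppose the minimum cut is at least $1$ and $\theta+\epsilon\le1.05$. Given $k$ orders that are $z$-complete up to $\theta+\epsilon$, we can find nine orders in $m\cdot\poly(kz/\epsilon)$ time such that every cut of weight at most $\theta$ that is an interval in some given order is an interval in at least seven of the nine.
\end{lemma}
\begin{proof}
Compute the generators of all $k$ orders, and run a breadth-first search in every component of their crossing graph. For $c=0,\ldots,8$, omit the layers whose number is $c$ modulo $9$. The remaining family is circular by Lemma~\ref{lem:layers}, and PQ-trees give an order for it. Each generator is omitted once, so the intersection of two generators is an interval in at least seven orders.

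It remains to implement the search. We start each component at the largest unvisited generator. When $S$ is dequeued we enqueue all unvisited generators $T$ that $S$ splits. These are exactly the unvisited generators that cross $S$. Indeed, the only other possibility is $T\supsetneq S$. If $S$ is the source, this contradicts its choice. Otherwise the parent of $S$ splits $S$, hence splits $T$, and $T$ is already visited.

For every generator and every order, we list its gaps or learn that there are more than $z$. To do this for an interval of order $i$ in order $j$, store at each position of order $i$ the positions of its two neighbors in order $j$. Range minimum and maximum queries then report the vertices with a neighbor outside the interval, in $O(1)$ time each.

In each order where $T$ has at most $z$ gaps, we register the maximal runs of vertices of $T$. If two cyclically consecutive runs are at most $z$ positions apart, we also put $T$ on a list attached to their pair of facing endpoints. When $S$ is dequeued, we go over the orders where it has at most $z$ gaps. We report and delete the runs that contain a gap of $S$ in their interior. We also empty the lists of the $O(z^3)$ nearby pairs that $S$ separates. Every reported generator is split by $S$, and by completeness none is missed.

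Finally, $N$ runs can be stored so that these operations take $O(1)$ amortized time. Cut the sorted list of their endpoints into blocks of size $\log N$. The runs with an endpoint in the block of the query are found from two words. One, precomputed for each position, marks those that contain the position, and the other marks those not yet deleted. Any other run to be reported covers the whole block, so we look for such runs only at the first query to each block. For this we use a centered interval tree with doubly linked lists, which is built in linear time from the sorted endpoints. It takes $O(\log N)$ time plus the size of the output.
\end{proof}

\section{Strong Partitions in Linear Time}\label{sec:strong}

Adapting a term of~\cite{HLRW}, call a partition \emph{$(k,q)$-strong} if every cut of weight at most $k$ has, in each cluster, a side with at most $q$ vertices. Refining a partition preserves this property. The constructions in~\cite{KT,HLRW} lose factors of $\log n$ in both $q$ and the running time. We avoid both losses.

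\begin{theorem}\label{thm:strong}
There are constants $a$ and $\kappa_0$ with the following property. Given a graph with degrees at most $1$ and an integer $\kappa\ge\kappa_0$, we can find a $(\kappa,\kappa^{19})$-strong partition of cost at most $n/\kappa$ in $O(m+n\kappa^a)$ time.
\end{theorem}

\subsection{Splitting a cluster along orders}

We first show how to strengthen a cluster when we have an order in which the cut has few gaps.

\begin{lemma}\label{lem:split}
Consider a graph on a set $X$ in which every vertex has at most $\Delta$ neighbors. Given $t$ orders of $X$ and numbers $k$ and $r\ge s$, in $t|X|\Delta\cdot\poly(r)$ time we can find a partition of cost at most $2k|X|/s$ with the following property. If a cut has weight at most $k$, a side of at most $r$ vertices, and at most $z$ gaps in one of the orders, then in every cluster it has a side of at most $(z+1)s$ vertices.
\end{lemma}
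\begin{proof}
Start with $Y=X$ and scan the orders one after another, as long as $|Y|\ge3r$. In each step take as a \emph{window} $I$ the next $s$ vertices that are still in $Y$. Apply Lemma~\ref{lem:local}(a) to the graph induced by $Y$, with all penalties equal to $k/r$. If there is $B\supseteq I$ with $F(B)\le2k$, then $|B|\le2r$, and we split $B$ off from $Y$.

Afterwards, process every cluster with fewer than $3r$ vertices. While some cut of weight at most $k$ inside it has, in one of the orders, $s$ consecutive vertices of the cluster on each side, split along that cut and continue with both parts. This takes $t\cdot\poly(r)$ time per cluster using maximum flows. Every split costs at most $2k$ and leaves parts of at least $s$ vertices, which gives the bound on the cost.

Now fix a cut as in the statement. In a final cluster of fewer than $3r$ vertices, one side does not contain $s$ consecutive vertices, so it has at most $(z+1)s$ vertices. The only other possible cluster is $Y$. In the order with at most $z$ gaps, all but fewer than $s$ vertices of $Y$ belong to windows for which no $B$ was found. No such window lies within the small side, since that side would have been a valid $B$. At most $z$ windows are split, and the claim follows.
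\end{proof}

\subsection{The recursion}

We now prove Theorem~\ref{thm:strong}. If $n\le\kappa^{19}$ we return a single cluster, and if there are no edges we return singletons. Otherwise we merge parallel edges and round the weights down to multiples of $u=n/(\kappa^2m)$. This can only decrease cuts, and it hides a cost of at most $n/\kappa^2$. Let
\[
p=\kappa^{-3},\qquad \omega=\kappa^{-25},\qquad k=\kappa^7,\qquad z=2k/\omega .
\]
Call an edge \emph{light} if its weight is below $\omega$. Throughout, $S$ is any cut of weight at most $\kappa$, and $o(\cdot)$ refers to growing $\kappa$. Every cost that we incur will be $o(n/\kappa)$.

\paragraph{Choosing seeds.}
Let $\ell(v)$ be the weight of the light edges at $v$, and let $\ell_Z(v)$ be the weight of those that lead to a set $Z$. We find a set $Z$ of \emph{seeds} with
\begin{equation}\label{eq:seeds}
|Z|\le2pn\qquad\text{and}\qquad\sum_v|\ell_Z(v)-p\,\ell(v)|\le n\sqrt{2p\omega}.
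\end{equation}
Let $y_x$ be the vector of weights of the light edges at $x$, indexed by their other endpoints, with one extra coordinate equal to $\sqrt\omega$. Then $\|y_x\|^2\le2\omega$. Choose the indicators $\xi_x\in\{0,1\}$ of $Z$ one at a time, each time minimizing the norm of the partial sum of the vectors $(\xi_x-p)y_x$. This takes linear time. A random choice with mean $p$ would add at most $2p\omega$ to the squared norm in expectation, so the final squared norm is at most $2p\omega n$. The extra coordinate gives the first bound in~\eqref{eq:seeds}, and Cauchy--Schwarz gives the second.

For every $v$, view its light edges to $Z$ as $\ell_Z(v)/u$ units, and build an expander on these units. Each expander edge becomes an edge of weight $u/9$ between the two corresponding seeds. The resulting graph on $Z$ has degrees at most $1$ and at most $9m/\kappa$ edges. If $S$ cuts one of its edges then $S$ cuts one of the two units, so $S$ has weight at most $\kappa$ in this graph. We partition it recursively with parameter $\kappa_1=\lceil\kappa\log\kappa\rceil$.

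\paragraph{Eliminating the light edges.}
\emph{Attach} $v$ to a cluster of seeds if $\ell_Z(v)\ge p/\kappa^2$ and more than half of $\ell_Z(v)$ goes to that cluster. If no cluster receives more than half, then the expander of $v$ contributes $\Omega(\ell_Z(v))$ to the cost, which is at most $2pn/\kappa_1$. By~\eqref{eq:seeds}, the sum of $\ell(v)$ over the unattached vertices is at most
\[
n/\kappa^2+O(n/\kappa_1)+n\sqrt{2\omega/p}=o(n/\kappa).
\]

The vertices attached to one cluster form a \emph{group}. The cluster of a nonempty group has at least $p/(2\kappa^2\omega)$ seeds, so there are at most $4\kappa^2\omega n$ groups. All but $\kappa_1^{19}$ seeds of the cluster are on the same side of $S$. A vertex of the group that lies on the other side is incident to cut edges of total weight at least $\kappa^{-5}/2-\omega\kappa_1^{19}\ge\kappa^{-5}/4$. So there are at most $8\kappa^6$ such vertices in all groups together. Moving them across gives a cut of weight less than $k$ that splits no group.

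Contract the groups and apply Lemma~\ref{lem:NI} with $t=k$ to the light edges between them. This unites the groups into \emph{classes}, at cost $8\kappa^9\omega n=o(n/\kappa)$. Apart from the same $8\kappa^6$ vertices, $S$ splits no class.

Let $G^*$ consist of the edges that are not light, together with an expander with unit weights on each class. Its degrees are at most $10$, its weights are at least $\omega$, and $S$ has weight at most $\kappa+72\kappa^6\le k$ in it. A partition of cost $o(n/\kappa)$ in $G^*$ separates only $o(n/\kappa)$ vertices from the largest parts of their classes, so its cost in $G$ is also $o(n/\kappa)$. From now on we work in $G^*$.

\paragraph{A coarse partition.}
Order each component of $G^*$ by the preorder of a spanning tree. Then $S$ has at most $z$ gaps in total. Let $b_0=(2z)^a$. Components with fewer than $b_0$ vertices become clusters. Cut the others into blocks of $b_0$ consecutive vertices, the last one possibly shorter. Contract the blocks and divide the weights by $10b_0$.

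The new graph has at most $2n/b_0$ vertices and degrees at most $1$. After assigning each of the at most $z$ split blocks to one side, $S$ has weight at most $2z$ in it. Partition it recursively with parameter $2z$, and intersect the clusters with the components. In $G^*$ this costs at most $10n/z$. In every cluster, $S$ now has a side of at most $q_0=b_0((2z)^{19}+z)$ vertices.

\paragraph{Halving the small side.}
Let $s=z\kappa^2$, and let $q\ge8zs$ be the current bound on the small side. In every cluster with more than $q$ vertices, contract blocks of $b=\lfloor q/(8zs)\rfloor$ consecutive vertices. If we assign the split blocks to the large side, then $S$ has weight at most $11bz$, at most $z$ gaps, and a side of at most $r=16zs+1$ blocks.

Apply Lemma~\ref{lem:split} with these parameters and $\Delta=10b/\omega$. Over all clusters this takes $n\cdot\poly(\kappa)$ time and costs $O(zn/s)=O(n/\kappa^2)$. The small side drops to at most $b((z+1)s+z)\le q/2$ vertices. After $O(\log q_0)=O(a\log\kappa)$ rounds it is below $8zs$, at total cost $o(n/\kappa)$.

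\paragraph{The final split.}
The bound $8zs$ depends on $\omega$, and we must remove this dependence. Replace every edge of weight $w$ by $\lfloor w/\omega\rfloor$ parallel units, and remove $\kappa^{23}$ maximal spanning forests of units, one after another. Intersect the clusters with the components of the last forest. All units between these components belong to earlier forests, so the cost is at most $2\omega\kappa^{23}n=2n/\kappa^2$.

Each cluster now lies in one tree of every forest. The cut $S$ contains at most $k/\omega=\kappa^{32}$ units, so it has at most $2\kappa^9$ gaps in the preorder of some forest. Apply Lemma~\ref{lem:split} to each cluster with all these orders, with $r=8zs$, and with windows of size $\kappa^9$. This costs at most $2n/\kappa^2$, and leaves sides of at most $(2\kappa^9+1)\kappa^9\le\kappa^{19}$ vertices.

\paragraph{Running time.}
Apart from the two recursive calls we spend $O(m+n\kappa^{a_0}\log q_0)$ time, where $a_0$ does not depend on $a$. Set $a=\max\{a_0,25\}+1$. The calls have parameters (edges, vertices, $\kappa$) bounded by $(9m/\kappa,\,2n/\kappa^3,\,\kappa_1)$ and $(10n/\omega,\,2n/b_0,\,2z)$. If $\kappa_0$ is large, the quantity $m+n\kappa^a$ summed over the two calls is at most half of its value for the current call. This proves Theorem~\ref{thm:strong}.

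\section{Finding the Nine Orders}\label{sec:nine}

We say that nine orders \emph{cover} $\theta$ if every cut of weight at most $\theta$ is an interval in at least seven of them. Any four such cuts are then intervals in a common order.

\subsection{Rounding a cut to the clusters}\label{sec:round}

This step is a version of the uncrossing in~\cite{HLRW}. We accept an exponential dependence on $1/\epsilon$ in return for a linear running time.

Consider a graph with degrees at most $8$. Every vertex has a \emph{charge} $\mu(v)\ge0$, which is zero until Section~\ref{sec:light}. We assume that $f(A)+\mu(A)\ge1$ for every nontrivial $A$. For a subset $A$ of a cluster $X$, let $\inn(A)$ be the weight between $A$ and $X\setminus A$. Let $\out(A)$ be $\mu(A)$ plus the weight between $A$ and $V\setminus X$. So $\inn(A)+\out(A)\ge1$. The \emph{boundary} of the partition is $\sum_X\out(X)$.

Fix $\epsilon\le1/100$ and $q\ge1/\epsilon$, and let $\gamma=\epsilon/(100q)$ and $Q=3/\gamma$. A cluster is \emph{small} if it has at most $Q$ vertices, and \emph{large} otherwise. Call $A$ \emph{cheap} if $\out(A)\le\inn(A)+\epsilon$.

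\begin{lemma}\label{lem:refine}
In $O(m+n\cdot\poly(q))$ time we can refine any partition, multiplying its boundary by at most $2^{O(1/\epsilon)}$, so that the following holds for every subset $A$ of a cluster $X$ with $\inn(A)\le2$. If $X$ is large and $|A|\le q$, then $A$ is cheap. If $X$ is small, then $A$ or $X\setminus A$ is cheap.
\end{lemma}
\begin{proof}
Merge parallel edges, and consider first a large cluster $X$. We use Lemma~\ref{lem:local} on the edges inside $X$ of weight at least $\gamma/q$, and connectivity refers to these edges. The penalty $h(v)$ is $\gamma$ plus the weight of the other edges at $v$ inside $X$, rounded up to a multiple of $\gamma$. Let $o(v)$ be $\out(v)$ rounded down to a multiple of $\gamma$. Then $F(B)\ge\inn(B)+\gamma|B|$, so $F(B)+o(B)\ge1$ for nonempty $B$. If $|B|\le q$, then also $F(B)\le\inn(B)+3\gamma q$.

Call $B$ \emph{bad} if it is connected, $F(B)\le3$, and $o(B)\ge F(B)+\epsilon/10$. We split off bad sets as long as $X$ is large. Each is small, decreases $\out(X)$ by at least $\epsilon/10$, and increases the boundary by at most $6$. So the boundary grows by a factor of $O(1/\epsilon)$.

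Suppose no bad set remains, and let $|A|\le q$ and $\inn(A)\le2$. Every component $B$ of $A$ has $o(B)<F(B)+\epsilon/10$, and hence $F(B)>0.45$. So there are at most four components, and $\out(A)\le F(A)+4\epsilon/10+\gamma q\le\inn(A)+\epsilon$.

To find bad sets we keep two lists of vertices, both initially equal to $X$. For a vertex on the first list, we use Lemma~\ref{lem:local}(a) to look for a set containing it with $F<1/4$. Every component of such a set is bad. When the first list is empty, Lemma~\ref{lem:local}(b) applies, and we use it to look for a bad set containing a vertex of the second list. A vertex leaves a list when its search fails. It rejoins both lists whenever $h(v)$, $o(v)$ or its set of neighbors changes, which happens $\poly(q)$ times. A set can become bad only through such a change at one of its vertices, so no bad set is missed. The updates scan the edges of each removed vertex once.

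Now consider a small cluster. While it has a set $A$ with $\inn(A)\le2$ such that neither side is cheap, split it and continue with both parts. A cut of weight below $1/4$ inside the cluster always qualifies. If there is none, we can list all cuts of weight at most $2$ in $\poly(q)$ time.

A cluster with $\out(X)=x$ is split only if $x\ge1$, and the corresponding values of its parts satisfy $x_1,x_2\le x-\epsilon$ and $x_1+x_2\le x+4$. If $x\le8$, it therefore ends in at most $M=2^{8/\epsilon}$ parts. If $x>8$, it ends in at most $M(x-4)/\epsilon$ parts. This follows by induction, using the bound on $x_1+x_2$ when both exceed $8$, and the bound $x-\epsilon$ when only one does. Each split adds at most $4$ to the boundary.
\end{proof}

Suppose the refined partition is also $(2,q)$-strong, and let $f(S)\le1.05$. In every cluster that $S$ splits, choose a cheap side. In a large cluster take the side with at most $q$ vertices, and in a small cluster use any fixed rule. Moving this side across the cut adds at most $\epsilon$ to its weight. A cheap side has $\inn(A)\ge(1-\epsilon)/2$, so at most two clusters are split. The resulting cut, which may be trivial, is the \emph{rounding} of $S$. It splits no cluster, has weight at most $f(S)+2\epsilon$, and differs from $S$ in at most $2Q$ vertices.

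\subsection{Undoing a contraction}

\begin{lemma}\label{lem:lift}
Let $G$ have degrees at most $8$ and minimum cut at least $1$. Let $\epsilon\le1/100$, $\kappa\ge\max\{\kappa_0,1/\epsilon\}$ and $\theta+7\epsilon\le1.05$. In $m\cdot\poly(\kappa)$ time we can contract $G$ to a graph $G'$ of total weight at most $2^{O(1/\epsilon)}n\log\kappa/\kappa$. Given nine orders that cover $\theta+7\epsilon$ in $G'$, we can find in the same time nine orders that cover $\theta$ in $G$.
\end{lemma}

The rest of this subsection proves the lemma. Apply Theorem~\ref{thm:strong} with the weights divided by $8$, and then Lemma~\ref{lem:refine} with $q=\kappa^{19}$. Call the result $\cX$. Clusters and roundings refer to $\cX$ unless stated otherwise.

\paragraph{Pieces.}
Merge parallel edges, and call an edge \emph{thick} if its weight is at least $\epsilon/(100Q^2)$. Let $\cD$ be the family of nontrivial sets $B$ that are connected by thick edges and have $|B|\le2Q$ and $f(B)\le2.5$. To list $\cD$, apply Lemma~\ref{lem:local}(b) to the thick edges. The penalty of a vertex is $\epsilon/(100Q)$ plus the weight of its other edges. If $n<100Q/\epsilon$, list all cuts of weight at most $2.5$ directly instead. Either way, every vertex lies in $\poly(\kappa)$ members of $\cD$.

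The edges that are not thick weigh at most $\epsilon/50$ in total inside any set of $2Q$ vertices. So a nontrivial set with at most $2Q$ vertices and weight at most $1.05$ belongs to $\cD$, because two thick components would have total weight at least $2$.

Similarly, let $f(S)\le1.05$, and break each side that is moved in the rounding of $S$ into thick components. Their weights sum to at most $2f(S)+3\epsilon<2.5$. So there are at most two components in all, and they belong to $\cD$. If both lie in the same small cluster, we call their union a \emph{piece} of $S$. Otherwise each component is a piece.

When there are two pieces, moving just one of them adds at most $2\epsilon$ to the weight of $S$. This is clear if they lie in different clusters. If they lie in one large cluster, then each is cheap by Lemma~\ref{lem:refine}, and the weight between them is at most $\epsilon/50$.

\paragraph{The contraction.}
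We choose \emph{terminals} that hit every $B\in\cD$ that lies in one cluster and has $\out(B)\ge1/5$. The numbers $5\out(v)$ form a fractional hitting set. So the number of terminals chosen by the greedy algorithm is $O(\log\kappa)$ times the boundary of $\cX$~\cite{Lovasz}.

Make every terminal a cluster of its own and apply Lemma~\ref{lem:refine} again, obtaining a partition $\cY$. We get $G'$ by contracting the clusters of $\cY$, and its total weight is as claimed. Expanding the contracted vertices turns the nine orders of $G'$ into nine \emph{base} orders of $G$.

\paragraph{Moves.}
Fix a base order and a set $D$ that meets at most two clusters. A \emph{move} for $D$ chooses one gap for each cluster $X$ that $D$ meets, with different gaps for different clusters. The gap must be next to a vertex of a small $\cY$-cluster that meets $D\cap X$. The move takes out the vertices of $D\cap X$ and inserts them together into this gap.

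Suppose we have a family of sets $D$ with every vertex in $\poly(\kappa)$ of them. Each of their moves shares a moved vertex or a gap with $\poly(\kappa)$ others. Color the moves greedily with $\poly(\kappa)$ colors so that such moves get different colors. For each color, perform all its moves at once, with gaps referring to positions in the base order. We call the results the \emph{moved orders} of the family.

Let $I$ be an interval of the base order that splits no cluster. A moved vertex lands next to the old position of a vertex of its own cluster, and each gap receives at most one set. So $I$ is an interval in every moved order. If a move for $D$ uses only gaps of $I$, then $I\sd D$ is also an interval in the order that performs it. The terminals guarantee that such a move exists.

\begin{lemma}\label{lem:slot}
Let $f(S)\le\theta+3\epsilon$, and suppose the rounding $I$ of $S$ is nontrivial. Let $D$ be the union of one or two pieces of $S$. There are at most four cuts of $G'$ of weight at most $\theta+7\epsilon$, one of them $I$, such that in any base order where they are intervals, some move for $D$ uses only gaps of $I$. If $D$ lies in one cluster, then $I$ and one other cut suffice.
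\end{lemma}
\begin{proof}
Let $D_j$ be the part of $D$ in a cluster $X_j$. Both $I$ and $I\sd D_j$ have weight at most $\theta+5\epsilon$. We have $f(I)\ge1$ and $f(I\sd D_j)\ge f(I)+\inn(D_j)-\out(D_j)$. Together with $\inn(D_j)+\out(D_j)\ge1$, this gives $\out(D_j)\ge2/5$. As $D_j$ is the union of at most two members of $\cD$, it contains a terminal.

Round $I\sd D_j$ with respect to $\cY$. In a large $\cY$-cluster this moves back the vertices of $D_j$, since $X_j$ is then large and $|D_j|\le q$. So the result is $I\sd E_j$, where $E_j\subseteq X_j$ is a union of small $\cY$-clusters that meet $D_j$. The set $E_j$ is nonempty because it contains the terminal. If $I$ and $I\sd E_j$ are intervals, then $\partial E_j$ meets $\partial I$, since otherwise $I\sd E_j$ would have at least four gaps. This settles the case of one cluster.

For two clusters we also require that $I\sd E_1\sd E_2$, which is the $\cY$-rounding of $S$, be an interval. Let $\partial I=\{g,g'\}$. We can choose different gaps for $E_1$ and $E_2$ unless both $\partial E_1$ and $\partial E_2$ miss the same one, say $g'$. In that case $\partial E_j=\{g,g_j\}$ for some $g_j$, because $I\sd E_j$ is an interval. Since $I\sd E_1\sd E_2$ is an interval, $g_1=g_2$. The disjoint sets $E_1$ and $E_2$ are then complementary. So they are the only two clusters, and $I$ is one of them. This contradicts $g'\notin\partial E_1$.
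\end{proof}

\paragraph{The first merge.}
We form a list that contains the following for each base order.
\begin{itemize}
\item The base order itself.
\item The moved orders of all possible pieces. These are the members of $\cD$ inside one cluster, and the unions of two members inside one small cluster.
\item The \emph{gathered} orders. We divide $\cD$ into $\poly(\kappa)$ families of disjoint sets. For each family, we bring the vertices of each of its sets next to one vertex of that set.
\end{itemize}

We claim that this list is $z$-complete up to $\theta+3\epsilon$, for some $z=\poly(\kappa)$. Let $S$ split $T$. Suppose the rounding of $S$ is an interval in a base order. Then $S$ has $O(Q)$ gaps in that order and in its moved orders. It has $\poly(\kappa)$ gaps in its gathered orders, since gathering a set creates gaps only if $S$ cuts a thick edge inside it. If $T$ or its complement is in $\cD$, then $T$ is an interval in one of these gathered orders, and we are done.

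Otherwise $|T|>2Q$, and the rounding $J$ of $T$ is nontrivial. Write $T=J\sd B_1\sd B_2$, where each $B_j$ is a piece or is empty, and let $T_j=J\sd B_j$. The rounding of $S$ and the cuts that Lemma~\ref{lem:slot} requires for $B_1$ and for $B_2$ are at most four cuts. So they are intervals in one base order, and each $T_j$ is an interval in that order or in one of its moved orders.

The sets $T\cap T_1$ and $T\cap T_2$ cover $T$ and intersect, so $S$ splits one of them, say $T\cap T_1=T_1\setminus B_2$. In the order where $T_1$ is an interval, successive vertices of this set are at most $Q+1$ positions apart, and both $S$ and $T$ have $O(Q)$ gaps. This proves the claim. We apply Lemma~\ref{lem:merge} with threshold $\theta+2\epsilon$ and obtain nine \emph{intermediate} orders.

\paragraph{The second merge.}
We add the intermediate orders to the list. We also add, for each base order, the moved orders of all sets $B_1\cup B_2$ of the following kind. The sets $B_1$ and $B_2$ are members of $\cD$, each inside one cluster, and a vertex of $B_1$ is next to a vertex of $B_2$ in some intermediate order.

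Every cut $S$ of weight at most $\theta$ is now an interval in some order of the list. If its rounding $I$ is trivial, a gathered order works. If $I$ is nontrivial and there is at most one piece, a base order or a moved order works. So suppose there are two pieces $B_1,B_2$. The cuts $I$, $I\sd B_1$ and $I\sd B_2$ have weight at most $\theta+2\epsilon$, and each is an interval in the first list. Hence all three are intervals in one intermediate order. If $\partial B_1\cap\partial B_2=\emptyset$ in that order, then
\[
|\partial S|=|\partial(I\sd B_1)|+|\partial(I\sd B_2)|-|\partial I|\le2 .
\]
Otherwise we have added the moves for $B_1\cup B_2$, and Lemma~\ref{lem:slot} applies. A second use of Lemma~\ref{lem:merge}, with threshold $\theta$, completes the proof of Lemma~\ref{lem:lift}.

\subsection{Graphs with few light edges}\label{sec:few}

\begin{lemma}\label{lem:few}
Let $0<\beta\le1$ be a constant. Suppose a graph has minimum cut at least $1$ and $O(m)$ edges, each of weight at most $2$. Suppose also that, for every $x\ge1$, only $O(m/x^\beta)$ edges are lighter than $1/x$. Then nine orders that cover $1.02$ can be found in $O(m)$ time.
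\end{lemma}
\begin{proof}
For a small constant $c>0$ and a large constant $L$, define
\begin{equation}\label{eq:params}
R_0=1,\qquad L_i=LR_i^c,\qquad R_{i+1}=L_iR_i,\qquad\kappa_i=\lceil L_i^2\rceil,\qquad\epsilon_i=\frac{1}{1000(i+1)^2}.
\end{equation}
Then $L_i=L^{(1+c)^i}$ is doubly exponential in $i$. So if $L$ is large enough in terms of $c$, any factor of the form $2^{O(1/\epsilon_i)}\log\kappa_i/\kappa_i$ is at most $1/L_i$.

At level $i$ we have a graph of total weight $O(m/R_i)$. If it has one vertex we stop. Otherwise we replace every vertex by a path of copies joined by edges of weight $2$, such that each copy receives original edges of total weight at most $4$. All degrees were at least $1$, so $O(m/R_i)$ copies suffice. The degrees are now at most $8$, and the cuts of weight below $2$ are unchanged. Lemma~\ref{lem:lift} with $\kappa_i$ and $\epsilon_i$ gives the graph of level $i+1$. On the way back it lifts the orders, and we keep one copy of each vertex. The thresholds are $\theta_0=1.02$ and $\theta_{i+1}=\theta_i+7\epsilon_i<1.04$.

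Every edge of level $i$ is an input edge or has weight $2$. There are $O(m/\sqrt{R_i})$ edges of weight at least $R_i^{-1/2}$, and $O(m/R_i^{\beta/2})$ lighter ones. So level $i$ takes $mR_i^{-\beta/2}\cdot\poly(\kappa_i)$ time. For small enough $c$ this is $O(m/R_i^{\beta/4})$, which sums to $O(m)$.
\end{proof}

\section{General Weighted Graphs}\label{sec:light}

Fix a minimum cut $S^*$ of the input graph. We transform the graph into one that satisfies Lemma~\ref{lem:few} and in which $S^*$ has weight at most $1.02$. Let $\lambda$ denote the weight of a minimum cut, and let $\delta>0$ be a small constant. In this section $d$ ranges over powers of two.

\subsection{Estimating the minimum cut}\label{sec:estimate}

\paragraph{Gathering the endpoints of light edges.}
We will leave light edges untouched during many rounds of contraction, and then need to locate their endpoints. To make this cheap, we first reduce the number of distinct endpoints.

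Compute a maximum spanning tree $T$ in linear time~\cite{FW}, and let $b$ be its smallest weight, so that $b\le\lambda\le mb$. Cap the weights at $2mb$ and round them down to multiples of $\delta b/m$. Let $c(x)$ be the number of components formed by the edges of weight at least $x$. If $c(x)\ge2$, one of these components is a cut of weight at most $2mx/c(x)$. Let $U$ be the smallest of these bounds over the powers of two $x$. Then $U=O(mb)$ and $c(x)\le1+4mx/U$ for all $x$. Cap the weights at $2U$.

For every $d$ above a large constant, consider the non-tree edges with weight in $(U/(2d),U/d]$. Sort their endpoints first by component with respect to $x=U/\sqrt d$, and then by the preorder of $T$. Within each component, form blocks of at most $\lceil d^{1/4}\rceil$ consecutive endpoints, and move every endpoint to the first vertex of its block. With radix sort and union-find along $T$~\cite{GT}, this takes $O(m)$ time for all $d$ together.

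A cut $S$ contains at most $f(S)\sqrt d/U$ tree edges of weight at least $x$, so it splits at most twice as many blocks. Its weight therefore changes by $O(d^{-1/4})f(S)$, and by at most $\delta f(S)$ over all $d$. Only $O(m/d)$ tree edges have weight at most $U/d$, and $d=O(m^2)$. We conclude that
\begin{equation}\label{eq:ends}
\text{the edges with weight in $(U/(2d),U/d]$ have $O(m/d^{1/4})$ distinct endpoints.}
\end{equation}

\paragraph{The estimate.}
We adapt Matula's algorithm~\cite{Matula}, with $\lambda$ now referring to the modified graph. Let $P_0$ be the total weight and $P_j=P_0/2^j$. In round $j$, a weight range of~\eqref{eq:ends} is \emph{active} if it and all lighter ranges together weigh more than $P_j$. So the inactive edges weigh at most $P_j$. If the current graph has $n_j\ge2$ vertices, apply Lemma~\ref{lem:NI} to the active edges with $t_j=P_j/n_j$, contract the clusters, and discard loops.

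At most $3P_j$ weight remains after round $j$, so $\lambda\le6P_j/n_{j+1}=12t_{j+1}$ if there is another round. Also $\lambda\le2t_0$. Hence the graph becomes a single vertex within $O(\log m)$ rounds. The first round that contracts across a minimum cut has $t_j\le\lambda$. So $t=\min_jt_j$ lies in $[\lambda/12,\lambda]$.

For the running time, consider a range with $m_d$ edges of weight about $w=U/d$. Let $M$ be the total weight of this range and the lighter ones. The range has $O(M/w)$ edges in its first active round, where $P_j<M$, and $O(P_j/w)$ edges in each later round $j$. This totals $O(M/w)$, which sums to $O(m)$ over all ranges.

The range becomes active after $O(\log(4dm/m_d))$ rounds. At that time we locate each of its distinct endpoints by following one pointer per round. By~\eqref{eq:ends} this takes $O(\min\{m_d,m/d^{1/4}\}\log(4dm/m_d))$ time, which also sums to $O(m)$.

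\paragraph{Scaling.}
Delete the edges lighter than $\delta t/m$. Try all scaling factors that are powers of $1+\delta$ and within a constant factor of $1/t$, and cap the scaled weights at $2$. For one of these $O(1)$ guesses, the minimum cut is at least $1$ and $f(S^*)\le1.01$. Assume for now that we have this guess.

From here on, \emph{class} $d$ consists of the edges with weight in $(1/(2d),1/d]$. Only $d=O(m)$ occurs. After scaling $U=\Omega(1)$, so by~\eqref{eq:ends} class $d$ has $O(m/d^{1/4})$ distinct endpoints.

\subsection{Reducing the number of light edges}

Let $\alpha=\min\{1/200,1/(4a+4)\}$, where $a$ is the constant of Theorem~\ref{thm:strong}. We first arrange the vertices so that $S^*$ has few gaps inside long segments.

\begin{lemma}\label{lem:line}
In $O(m)$ time we can arrange the vertices on a line and, for every class $d$, divide the line into at most $1+4m/d$ segments, such that $S^*$ has $O(d^\alpha)$ gaps inside the segments. The divisions become coarser as $d$ grows.
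\end{lemma}
\begin{proof}
We contract the graph in levels, with the parameters~\eqref{eq:params}. Level $i$ has total weight at most $2m/R_i$, and hence at most $1+4m/R_i$ vertices. At level $i$ the classes $d>R_i\kappa_i$ are inactive, and they weigh at most $m/(R_i\kappa_i)$ in total. They are represented only by charges: the charge of a vertex is the total weight of the inactive edge ends in it.

Replace the vertices by paths of copies for the active edges, as in Lemma~\ref{lem:few}, leaving each charge on one copy. Apply Theorem~\ref{thm:strong} and Lemma~\ref{lem:refine}, and contract the clusters and the paths. The boundary is $2^{O(1/\epsilon_i)}m/(R_i\kappa_i)$, so the next level has total weight at most $2m/R_{i+1}$.

Level $i$ takes $(m/R_i)\poly(\kappa_i)$ time, plus $O(1)$ per active edge. There are $O(m/\sqrt{R_i})$ edges of weight at least $R_i^{-1/2}$. Since $R_i$ grows doubly exponentially, an edge is both active and lighter than $R_i^{-1/2}$ at only $O(1)$ levels. Class $d$ becomes active within $O(\log d)$ levels, so locating its endpoints takes $O(md^{-1/4}\log d)$ time. The total is $O(m)$.

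Arrange the vertices so that every vertex of every level is a segment. For class $d$ use the first level $i$ with $R_i\ge d$, or the whole line if the contraction ends earlier. Round $S^*$ from level to level. The charges account for the inactive edges, so its weight stays below $1.01+2\sum_j\epsilon_j<1.05$.

Rounding at level $j$ moves at most $2Q_j=\poly(\kappa_j)$ vertices of that level, each of which is a segment. The cut obtained at level $i$ has no gaps inside the segments of that level. So $S^*$ has at most $4\sum_{j<i}Q_j$ such gaps. As $R_j<d$ for $j<i$, this is $O(d^\alpha)$ if $c$ is small enough.
\end{proof}

We now replace every class $d\ge d_0$, where $d_0$ is a large constant, by $O(m/d^{2\alpha})$ edges. No cut will become lighter, and $S^*$ will gain only $O(d^{-\alpha})$.

\paragraph{Blocks.}
Let $g=\lceil d^{1-2\alpha}\rceil$. Sort the endpoints of class $d$ along the line, and cut them into $N=O(m/g)$ blocks. Each block has at most $g$ endpoints and lies inside one segment. Move every endpoint to the first vertex of its block. To compensate, add weight $g/d$ between every two consecutive vertices of a segment.

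A cut that splits a block loses at most $g/d$ by the move, and gains $g/d$ at a gap spanned by this block alone. So no cut becomes lighter. By Lemma~\ref{lem:line}, $S^*$ gains $O(d^\alpha g/d)=O(d^{-\alpha})$.

Over all classes we create just one \emph{line edge} per gap. Its weight is determined by the first class for which the gap lies inside a segment. A line edge lighter than $d^{-2\alpha}$ must join two segments of class $d$, so there are at most $4m/d$ such edges.

\paragraph{Stars.}
Consider class $d$ as a graph on its $N$ blocks, with parallel edges merged. Its degrees are at most $g/d$, and $S^*$ has weight at most $2$ in it. Multiply the weights by $d/g$ and apply Theorem~\ref{thm:strong} with $\kappa=\lceil2d/g\rceil=\Theta(d^{2\alpha})$. This takes time linear in the size of the class, plus $O(N\kappa^a)=O(m/\sqrt d)$. Returning to the unscaled weights, we set aside the following edges and keep them unchanged.
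\begin{enumerate}
\item The edges between clusters. There are at most $2gN/\kappa=O(m/d^{2\alpha})$ of them.
\item The edges of weight at least $d^{-1/2}$. There are at most $m/\sqrt d$ of them.
\item Repeatedly, the remaining edges of a block whose remaining degree is below $d^{-1/4}$. The block is then removed from its cluster. This gives $O(Nd^{3/4})$ edges.
\item The remaining edges of every cluster that is left with at most $2d^{1/4}$ blocks. This gives $O(Nd^{1/4})$ edges.
\end{enumerate}
In every other cluster we replace the remaining edges by a star. Its center is a new vertex, joined to each block by an edge whose weight is the remaining degree of the block. Class $d$ has now been replaced by $O(m/d^{2\alpha})$ edges, each heavier than $1/(2d)$.

Wherever its center is placed, a star contributes at least as much to a cut as the edges it replaces. A center has degree at least $2$, and centers are not adjacent to each other. So the minimum cut is still at least $1$.

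To extend $S^*$, let $A$ be its side with at most $\kappa^{19}$ blocks in the cluster, and put the center on the other side. The star contributes the sum $x\ge|A|d^{-1/4}$ of the remaining degrees in $A$. The replaced edges contributed at least
\[
x-|A|^2d^{-1/2}\ \ge\ x\,(1-\kappa^{19}d^{-1/4})\ \ge\ x\,(1-O(d^{-\alpha})).
\]
So $S^*$ gains $O(d^{-\alpha})$ from all the stars of class $d$ together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the correct guess in Section~\ref{sec:estimate}, the construction above takes $O(m)$ time. It gives a graph that satisfies Lemma~\ref{lem:few} with $\beta=2\alpha$. If $d_0$ is large enough, the extension of $S^*$ has weight at most $1.02$ in this graph. We compute the nine orders and delete the centers from them. Then $S^*$ is an interval in at least seven of these orders.

We run this procedure for each of the $O(1)$ guesses, abandoning a guess if a step fails or the time bound is exceeded. We search every resulting order with Lemma~\ref{lem:sweep}, using the original graph and its exact weights, and return the lightest cut found. Every candidate is a nontrivial cut of the input, and one of the searches includes $S^*$, so the result is a minimum cut.
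\end{proof}

\end{document}
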